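\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ob}{\mathcal{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Rok}{\mathrm{Rok}}
\newcommand{\eps}{\varepsilon}

\title{Annealing, local algorithms and entropy of tail-trivial Gibbs measures over free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every tail-trivial Markov chain over a finitely generated free group is a weak* limit of factors of i.i.d. The same holds for every tail-trivial invariant Gibbs measure of a finite-range potential. Thus local algorithms reach the reconstruction threshold of any spin system on a regular tree of even degree. The approximating factors come from slow annealing, and they attain the full entropy. Outside the case of equality in the Kesten--Stigum bound, and in particular whenever the Gibbs measure is unique, the annealing can be reversed. This identifies the sofic entropy along every sofic approximation. It also gives the Rokhlin entropy of the product with a large enough Bernoulli shift.
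\end{abstract}

\section{Introduction}

An action of a free group has three main entropy invariants: the $f$-invariant \cite{B10a}, sofic entropy \cite{B10b} and Rokhlin entropy \cite{S19}. To show that they agree for a given process, one has to build many finite models of it and also to encode it economically. Alpeev \cite{A17} did this, over all sofic groups, for Gibbs measures that satisfy Dobrushin's condition or are attractive and unique. His method is to reveal the spins in a random order and to use a bound of Seward \cite{S16}. Austin and Podder \cite{AP18} and Brice\~no \cite{Br21} obtained related formulas under strong spatial mixing.

These arguments need the decay of correlations to survive when a random set of spins is revealed. A similar need arises when a Gibbs measure is built from i.i.d.\ labels by sequential sampling or by stochastic localization, as in \cite{NSZ22}. This is a serious restriction, since revealing spins can drive a system into a glassy phase \cite{CB12}.

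The intrinsic condition on a Gibbs measure is triviality of its tail, which on trees is also called non-reconstruction. Physicists predict that slow annealing stays in equilibrium for as long as this condition holds \cite{ZK10}. The relation between tail triviality and factors of i.i.d.\ is discussed by Lyons \cite{L17}, and the classification of Markov chains over free groups is listed as a major problem in \cite{B18}. Criteria for a Markov chain to have models on \emph{random} regular graphs are given in \cite{BBS22}. Here we show that tail triviality alone yields models on \emph{all} locally tree-like graphs, and that a local algorithm finds them.

Throughout, $G$ is a free group with a basis $S$ of size $r$, where $2\le r<\infty$. We identify $G$ with the tree whose edges are $\{v,sv\}$. For a finite set $A$, the group acts on $A^G$ by $(gx)_v=x_{vg}$. An invariant measure $\mu$ on $A^G$ is a \emph{Markov chain} if, given $x_v$, the configurations on the $2r$ branches at $v$ are independent. We denote the law of $x_e$ by $\pi$, and we assume that $\pi>0$ and $|A|\geq 2$. Let $\lambda_g$ be the maximal correlation between $x_e$ and $x_g$. The \emph{Kesten--Stigum number} of $\mu$ is
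\[
\varrho(\mu)=\lim_{n\to\infty}\Delta_n^{1/n},\qquad \text{where } \Delta_n=\sum_{|g|=n}\lambda_g^2 .
\]
For an isotropic reversible chain with second eigenvalue $\lambda$ it equals $(2r-1)\lambda^2$. Tail triviality forces $\varrho(\mu)\le 1$. We write $h_\Sigma$ for sofic entropy along a sofic approximation $\Sigma=(\sigma_i:G\to\Sym(V_i))$, and $h_{\Rok}$ for Rokhlin entropy.

\begin{thm}\label{main}
Let $\mu$ be a tail-trivial Markov chain over $G$.
\begin{enumerate}
\item For every neighbourhood $\Ob$ of $\mu$ and every $\eps>0$ there is a block factor of i.i.d.\ with law in $\Ob$ and with the following property. Along every sofic approximation, the labellings $\tau_i\in A^{V_i}$ produced by the same local rule satisfy
\[
\liminf_{i} H(\tau_i)/|V_i|\ge f(\mu)-\eps .
\]
In particular $\mu$ is weakly contained in a Bernoulli shift, and $h_\Sigma(\mu)\ge f(\mu)$ for every $\Sigma$.
\item If $\varrho(\mu)\neq1$, then $h_\Sigma(\mu)=f(\mu)$ for every $\Sigma$. Moreover, if $\mathbf B$ is a Bernoulli shift with a finite base of entropy $b\ge\log|A|$, then
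\[
h_{\Rok}(\mu\times \mathbf B)=h_\Sigma(\mu\times \mathbf B)=f(\mu)+b .
\]
\end{enumerate}
\end{thm}

\begin{cor}\label{gibbs}
Let $\mu$ be an invariant Gibbs measure for a real-valued finite-range potential over $G$. If $\mu$ is tail-trivial, then it is a weak* limit of factors of i.i.d. If $\mu$ is the only Gibbs measure, then in addition $h_\Sigma(\mu)=f(\mu)$ for every $\Sigma$, and $h_{\Rok}(\mu\times\mathbf B)=f(\mu)+b$ for every Bernoulli shift $\mathbf B$ with a finite base of large enough entropy $b$.
\end{cor}

This follows from Theorem \ref{main} and Lemmas \ref{recoding} and \ref{unique}. Tail triviality cannot be replaced by a weaker threshold in general. For the free Ising measure it is equivalent to $\varrho\le1$, and for $\varrho>1$ that measure is not a limit of factors of i.i.d.\ (see \cite{L17}).

Three things are not proved here. We do not show that $\mu$ itself is a factor of i.i.d. We do not remove the factor $\mathbf B$ from the statement on Rokhlin entropy. Finally, part 2 leaves out the case $\varrho(\mu)=1$.

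The proof never reveals spins. Instead it changes the measure by small local steps. A \emph{move} consists of finite sets $\Lambda\subset W\subset G$, a probability kernel $\kappa$ from $A^{W\setminus\Lambda}$ to $A^\Lambda$, and a random set of centres $C\subset G$. The set $C$ must be a block factor of i.i.d., and the sets $Wv$, $v\in C$, must be disjoint. To perform the move on $x\sim\nu$, take $C$ independent of $x$ and, independently for each $v\in C$, resample $x_{\Lambda v}$ from $\kappa(\cdot\mid x_{(W\setminus\Lambda)v})$. Denote the law of the result by $\nu'$. The \emph{heat} of the move is
\[
Q=\Prb(e\in C)\,\bigl(\E_\nu H(\kappa(\cdot\mid x_{W\setminus\Lambda}))-H_\nu(x_\Lambda\mid x_{W\setminus\Lambda})\bigr).
\]
Both $\nu'$ and $Q$ are continuous functions of $\nu$. A \emph{protocol} is a finite sequence of moves, and its heat is the sum of their heats. We say that $\nu_0$ \emph{leads to} $\nu_1$ \emph{with heat} $Q$ if, for every neighbourhood of $\nu_1$ and every $\eps>0$, some protocol started at $\nu_0$ ends in that neighbourhood and has heat at least $Q-\eps$.

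Theorem \ref{main} rests on two statements, both proved in Section \ref{sec:sofic}.

\begin{thm}\label{annealing}
Let $\mu$ be a tail-trivial Markov chain. Then $\pi^G$ leads to $\mu$ with heat $f(\mu)-H(\pi)$. If $\varrho(\mu)\ne1$, then $\mu$ leads to $\pi^G$ with heat $H(\pi)-f(\mu)$.
\end{thm}

We say that random labellings $\tau_i\in A^{V_i}$ \emph{model} $\nu$ if their empirical measures converge to $\nu$ in probability.

\begin{prop}\label{secondlaw}
Let a move send $\nu$ to $\nu'$ with heat $Q$.
\begin{enumerate}
\item If $\tau_i$ model $\nu$, then the labellings $\tau_i'$ obtained by performing the move on $V_i$ model $\nu'$, and $H(\tau_i')\ge H(\tau_i)+(Q-o(1))|V_i|$. Consequently $h_\Sigma(\nu')\ge h_\Sigma(\nu)+Q$.
\item Let $x$ and $\beta$ be finite-valued processes defined on a mixing action $\Omega$, with $x$ of law $\nu$, and let $\eps>0$. Then on the product of $\Omega$ with a Bernoulli shift $Y$ there are finite-valued processes $x'$ and $\beta'$ such that $x'$ has law $\nu'$, the pair $(x,\beta)$ is a function of $(x',\beta',Y)$, and
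\[
H(\beta'_e)\le\max\{H(\beta_e)-Q,\,0\}+\eps .
\]
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
A protocol started at $\pi^G$ produces a block factor of i.i.d. Labellings with law $\pi^{V_i}$ model $\pi^G$ and have entropy $H(\pi)|V_i|$. So part 1 follows from the first half of Theorem \ref{annealing}, Proposition \ref{secondlaw}(1), and upper semicontinuity of $h_\Sigma$.

For part 2, fix $\eps>0$. Take a protocol $\mu=\nu_0,\nu_1,\dots,\nu_n$ with accumulated heats $Q_0=0,Q_1,\dots,Q_n$ such that
\[
Q_n\ge H(\pi)-f(\mu)-\eps,\qquad H_{\nu_n}(x_e)\le H(\pi)+\eps .
\]
By Proposition \ref{secondlaw}(1), $h_\Sigma(\mu)+Q_j\le h_\Sigma(\nu_j)\le H_{\nu_j}(x_e)$. The case $j=n$ gives $h_\Sigma(\mu)\le f(\mu)+2\eps$. Since $h_\Sigma(\mu)\ge0$ by part 1, we also get $Q_j\le\log|A|\le b$ for all $j$.

The action $\mu\times\mathbf B$ is free and mixing. Apply Proposition \ref{secondlaw}(2) to the successive moves, with error $\eps/n$ each time, starting with the coordinate process of $\mathbf B$ as $\beta$. After $j$ moves the second process has one-site entropy at most $b-Q_j+j\eps/n$. Hence, for a Bernoulli shift $Y$,
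\[
h_{\Rok}(\mu\times\mathbf B\times Y\mid Y)\le H_{\nu_n}(x_e)+b-Q_n+\eps\le f(\mu)+b+3\eps .
\]
Seward \cite{S16} proved that $h_{\Rok}(\Omega\times Y\mid Y)=h_{\Rok}(\Omega)$ whenever $\Omega$ is a free action of finite Rokhlin entropy and $Y$ is Bernoulli. So $h_{\Rok}(\mu\times\mathbf B)\le f(\mu)+b$. In the other direction, adjoining i.i.d.\ labels to models of $\mu$ gives $h_\Sigma(\mu\times\mathbf B)\ge h_\Sigma(\mu)+b$, and $h_\Sigma\le h_{\Rok}$ by \cite{B10b}.
\end{proof}

Theorem \ref{annealing} is proved by a continuity argument. Among all measures that protocols can approach, we minimize a free energy. A minimizer must be a Gibbs measure. This step follows Holley's free energy argument \cite{H71}, whose sofic versions are in \cite{Sh23,BM21}, and it is also related to \cite{LMRRW24}. The main new step is Proposition \ref{isolation}. It says that, near a tail-trivial chain with $\varrho<1$, a Gibbs measure that is a limit of factors of i.i.d.\ must itself be a Markov chain. So the minimizer cannot leave a path of tail-trivial chains.

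\subsection{Example: colourings and independent sets}

Let $d=2r$. By Petersen's theorem every finite $d$-regular graph is a Schreier graph of $G$. So any sequence of such graphs with girth tending to infinity is a sofic approximation.

The Markov chain of uniform proper $q$-colourings has $f=\log q+r\log(1-1/q)$. Sly \cite{Sl09} proved that it is tail-trivial when
\begin{equation}\label{sly}
d\le q\,(\log q+\log\log q+1-\log2-o_q(1)).
\end{equation}
Bhatnagar, Sly and Tetali \cite{BST10} proved that the hard-core chain is tail-trivial up to density $(\log d+(1-o_d(1))\log\log d)/d$. Theorem \ref{main}(1) therefore gives the following. In its second statement we delete the few chosen vertices that have a chosen neighbour.

\begin{cor}
Let $d$ be even and $\eps>0$. Let $\Gamma$ be a $d$-regular graph on $n$ vertices whose girth is large enough in terms of the other parameters.
\begin{enumerate}
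\item Under \eqref{sly}, $\Gamma$ has at least $\exp\bigl(n(\log q+\frac d2\log(1-\frac1q)-\eps)\bigr)$ colourings with $q$ colours and at most $\eps n$ monochromatic edges.
\item $\Gamma$ has an independent set of size $(\log d+(1-o_d(1))\log\log d)\,n/d$.
\end{enumerate}
Once the edges are labelled by generators, such a colouring or independent set is found by a local algorithm in a bounded number of rounds.
\end{cor}

For comparison, the greedy algorithm gives independent sets of density $(\log d+O(1))/d$ \cite{LW07}, and no local algorithm can improve the leading term \cite{RV17}.

\section{Preliminaries and conventions}

Spaces of measures carry the weak* topology. We write $B_n$ for the ball of radius $n$ around $e$, and $\KL$ for relative entropy. The \emph{density} of an invariant random set of vertices is the probability that it contains $e$. The density of an invariant random set of directed edges is the expected number of its members that start at $e$. For functions on $A$, the norm $|\cdot|$ and the inner product are those of $L^2(\pi)$. A measure is tail-trivial if and only if, for every finite $\Lambda$, the conditional law of $x_\Lambda$ given $x_{G\setminus B_n}$ converges in probability to the law of $x_\Lambda$.

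\subsection{Sofic entropy}

Since $G$ is free, we may take the maps $\sigma_i$ to be homomorphisms. For each $R$, all but $o(|V_i|)$ vertices of $V_i$ then have an $R$-ball isomorphic to $B_R$. Local rules are applied at such vertices, with $R$ large compared with the rule. The empirical measure of $\tau\in A^{V_i}$ is the law of $(\tau(\sigma_i^gv))_{g\in G}$ for a uniformly chosen $v\in V_i$. Let $\Hom(i,\Ob)$ be the set of labellings with empirical measure in $\Ob$. Then
\[
h_\Sigma(\nu)=\inf_{\Ob\ni\nu}\limsup_i\frac{\log|\Hom(i,\Ob)|}{|V_i|}.
\]
This function is upper semicontinuous, and it is at most $H_\nu(x_e)$.

If $\tau_i$ model $\nu$, then $\limsup H(\tau_i)/|V_i|\le h_\Sigma(\nu)$. If $h_\Sigma(\nu)>-\infty$, then equality is attained along a subsequence by uniform elements of $\Hom(i,\Ob_i)$, for suitable shrinking neighbourhoods $\Ob_i$. By Chebyshev's inequality, applying a local rule with independent randomness to models of $\nu$ gives models of the image of $\nu$.

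\subsection{The $f$-invariant}

The \emph{edge marginal} $m(\nu)$ is the family of the laws $m_s$ of $(x_e,x_s)$, $s\in S$. For an edge marginal $m$ with vertex marginal $\pi$, put
\[
F(m)=\sum_{s\in S}H(m_s)-(2r-1)H(\pi).
\]
There is exactly one Markov chain with edge marginal $m$. The $f$-invariant is upper semicontinuous, and $f(\nu)\le F(m(\nu))$ \cite{B10a}. Equality holds if and only if $\nu$ is a Markov chain \cite{B10d}.

By \cite{B10c}, $f(\nu)$ is given by the formula for $h_\Sigma(\nu)$, with $|\Hom(i,\Ob)|$ replaced by its expectation over a uniformly random homomorphism $G\to\Sym(\{1,\dots,i\})$. Apply Markov's inequality and the Borel--Cantelli lemma to a countable base of open sets, for each alphabet. Passing to a subsequence, we obtain a sofic approximation $\Sigma_0$ with
\begin{equation}\label{sigma0}
h_{\Sigma_0}(\nu)\le f(\nu)\le F(m(\nu))\qquad\text{for all invariant }\nu .
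\end{equation}

\subsection{Limits of factors of i.i.d.}

Let $\W$ be the class of finite-alphabet processes that are weak* limits of block factors of i.i.d. It is closed under limits and under moves. It is also closed under finite-alphabet factors, because measurable codes can be approximated by block codes. Every $\nu\in\W$ has $h_{\Sigma_0}(\nu)\ge0$, so $F(m(\nu))\ge0$.

We need two properties of $\W$. The first is standard. The second is based on the edge density bound for sparse factors of i.i.d., as in \cite{R16}.

\begin{lem}\label{weak}
Let $\nu\in\W$.
\begin{enumerate}
\item If $u\in L^2(\nu)$ has mean zero, then
\[
\Bigl\|\sum_{|g|=L}c_g\,u\circ g\Bigr\|_2\le(L+1)\Bigl(\sum_{|g|=L}c_g^2\Bigr)^{1/2}\|u\|_2 .
\]
\item Let $U\subset G$ be an equivariant function of $x\sim\nu$, of density $p<1/3$. Using extra randomness, one can delete from $U$ an invariant random set of density $O_r(p/\log(1/p))$ so that all remaining components are finite.
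\end{enumerate}
\end{lem}

\begin{proof}
For a Bernoulli shift, the mean-zero functions form a multiple of the regular representation, so (1) is Haagerup's inequality \cite{Ha79}. It passes to factors, then to weak* limits when $u$ is a cylinder function, and then to all $u$ by density.

For (2), put $p_s=\Prb(e\in U,\ s\in U)$. Consider the indicator process of $U$. Its vertex entropy is at least $p\log(1/p)$. Its entropy on an $s$-edge is at most $(2p-p_s)\log(1/p)+5p$. So the inequality $F\ge0$ gives
\[
\E\bigl[(\deg_U(e)-2)\,1_{e\in U}\bigr]=2\Bigl(\sum_{s\in S} p_s-p\Bigr)\le\frac{10rp}{\log(1/p)} .
\]
The right side increases with $p$, so the same bound holds for every equivariant subset of $U$.

Let $U_0=U$, and let $U_{j+1}$ consist of the vertices of $U_j$ with at least two neighbours in $U_j$. Put $N=\lceil\log(1/p)\rceil$. For some $j<N$, the set $U_j\setminus U_{j+1}$ has density at most $p/N$. The bound above then shows that the vertices of degree at least $3$ in $U_j$ have density at most $10rp/\log(1/p)+2p/N$. Delete them, and also delete each vertex of $U$ independently with probability $1/N$.

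Any ray in $U$ eventually lies in $U_j$. There are only countably many rays in $U_j$ that avoid the vertices of degree at least $3$, and each of them almost surely loses a vertex. So no ray survives.
\end{proof}

\section{Gibbs measures}

\subsection{General definitions}

Let $\mu$ be a Markov chain with edge marginal $m$. Put $w_s(a,b)=m_s(a,b)/(\pi(a)\pi(b))$ and $w_{s^{-1}}(a,b)=w_s(b,a)$. The law of $\mu$ on a finite subtree is the product of the \emph{vertex weights} $\pi(x_v)$ and the \emph{edge weights} $w_s(x_v,x_{sv})$. Some edge weights may vanish. Given any positive vertex and edge weights, a \emph{Gibbs measure} is a measure under which the conditional law on each finite set, given its complement, is proportional to the product of the weights that meet this set.

Define $(P_{uy}\psi)(a)=\E_\mu[\psi(x_y)\mid x_u=a]$. These operators multiply along geodesics, and $\lambda_g$ is the norm of $P_{eg}$ on mean-zero functions. In particular $\Delta_{n+l}\le\Delta_n\Delta_l$, so $\varrho(\mu)$ exists.

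For $t\in[0,1]$, let $\mu_t$ be the Markov chain with edge marginal
\[
m^t_s=t\,m_s+(1-t)\,\pi\otimes\pi .
\]
Thus $\mu_0=\pi^G$, $\mu_1=\mu$, and $m^t>0$ for $t<1$.

\begin{lem}\label{path}
We have $\varrho(\mu_t)=t^2\varrho(\mu)$. If $\mu$ is tail-trivial, then so is $\mu_t$.
\end{lem}

\begin{proof}
On mean-zero functions, each one-step operator is multiplied by $t$. This proves the first claim.

To sample $\mu_t$, cut each edge independently with probability $1-t$, and run independent copies of the chain on the resulting clusters. Given the cuts, the field is an independent product of tail-trivial fields. So a tail event has conditional probability $0$ or $1$. Restoring one edge replaces the conditional law by an absolutely continuous one. Hence this value does not depend on any finite set of edges, and Kolmogorov's zero--one law applies.
\end{proof}

The next lemma is a version of the fact that extremal Gibbs measures on trees are Markov chains \cite[Chapter 12]{G11}.

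\begin{lem}\label{recoding}
Let $\mu$ be a tail-trivial invariant Gibbs measure for a finite-range potential. For large $R$, the isomorphic process $(x_{B_Rv})_{v\in G}$ is a tail-trivial Markov chain.
\end{lem}

\begin{proof}
Let $R$ exceed the diameters of the interactions. Given $x_{B_R}$ and $x_{G\setminus B_n}$, the configurations on the branches at $e$ are independent. Let $n\to\infty$. Since the tail is trivial and $x_{B_R}$ takes finitely many values, they are independent given $x_{B_R}$ alone. For $v$ in a given branch, $B_Rv$ lies in the union of that branch and $B_R$. This gives the Markov property. The recoding does not change the tail.
\end{proof}

\subsection{The Kesten--Stigum number}

Let $Y$ be a set of vertices at distance $n$ from a vertex $u$. For $y\in Y$, let $1+\theta_y\ge0$ be functions on $A$ with $\pi(\theta_y)=0$. Such functions $\theta_y$ are bounded in terms of $\pi$. Put
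\[
N(a)=\E_\mu\Bigl[\prod_{y\in Y}(1+\theta_y(x_y))\Bigm| x_u=a\Bigr].
\]
Suppose that $1+\theta\ge0$ satisfies $\pi(\theta)=0$ and $\pi(N)(1+\theta)=N$, where we allow $\pi(N)=0$. Then
\begin{equation}\label{expansion}
\Bigl|\theta-\sum_{y\in Y}P_{uy}\theta_y\Bigr|\le K_n\sum_{y\ne y'}|\theta_y||\theta_{y'}|
\end{equation}
for a constant $K_n$. Indeed, expanding the product shows that both $N-1-\sum P_{uy}\theta_y$ and $\pi(N)-1$ are bounded by a multiple of the last sum, and $1+\theta=N-(\pi(N)-1)(1+\theta)$.

We will use the following remark twice. Let $(d_n)$ be submultiplicative, with $d_0=1$ and growth rate $\varrho>1$, and let $\sqrt\varrho<\gamma<\varrho$. Then $\sum_j d_j\gamma^{-2j}<\infty$. Also, $d_n\gamma^{-n}\to\infty$, so there are infinitely many $n$ with
\begin{equation}\label{record}
d_j\le d_n\gamma^{j-n}\qquad\text{for all }j\le n .
\end{equation}

The next lemma is the Kesten--Stigum bound. We include a proof because our chains need not be isotropic.

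\begin{lem}\label{KS}
If $\mu$ is tail-trivial, then $\varrho(\mu)\le1$.
\end{lem}

\begin{proof}
Suppose not, and let $n$ satisfy \eqref{record} for $d_j=\Delta_j$. Some member $\psi$ of an orthonormal basis of the mean-zero functions satisfies $\sum_{|g|=n}|P_{eg}^*\psi|^2\ge\Delta_n/|A|$. The variable $Z=\sum_{|g|=n}(P_{eg}^*\psi)(x_g)$ then has $\E[Z\psi(x_e)]\ge\Delta_n/|A|$.

Suppose that the geodesics from $e$ to $g$ and to $g'$ separate at $v$. Then the pair $(g,g')$ contributes at most $\lambda_v^2\lambda_{gv^{-1}}^2\lambda_{g'v^{-1}}^2$ to $\E Z^2$. Therefore
\[
\E Z^2\le\sum_{j\le n}\Delta_j\Delta_{n-j}^2\le\Delta_n^2\sum_j\Delta_j\gamma^{-2j}.
\]
So $\psi(x_e)$ has correlation bounded below with functions of arbitrarily distant spheres. This contradicts tail triviality.
\end{proof}

\begin{lem}\label{unique}
If a finite-range potential has a unique Gibbs measure, then the chain of Lemma \ref{recoding} has $\varrho<1$.
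\end{lem}

\begin{proof}
A unique Gibbs measure is tail-trivial, so Lemma \ref{recoding} applies. In the construction above take $u=e$, and let $Y$ be the whole sphere of radius $n$. When $\pi(N)>0$, the function $1+\theta$ is the density of a mixture of conditional laws of the root given distant spins. So uniqueness implies that $\theta\to0$ as $n\to\infty$, uniformly in $(\theta_y)$.

The chain is mixing, so $\max_{|g|=n}\lambda_g\to0$. By submultiplicativity this convergence is exponential. It therefore suffices to show that $d_n=\sum_{|g|=n}\lambda_g$ has growth rate at most $1$.

Suppose not, and let $n$ satisfy \eqref{record}. As in the previous proof, there is a unit vector $\psi$ with $\sum_y|P_{ey}^*\psi|\ge d_n/|A|$. For small $\delta>0$, let $\theta_y$ be the positive multiple of $P_{ey}^*\psi$ of norm $\delta/d_n$, or $0$ if $P_{ey}^*\psi=0$. Then $|\sum_yP_{ey}\theta_y|\ge\delta/|A|$.

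Compute $\theta$ level by level, using \eqref{expansion} for one step at a time. Let $a_j$ be the largest norm obtained after $j$ steps. The error terms have mean zero, so
\[
a_j\le\delta\, d_j/d_n+K\sum_{i<j}d_{j-1-i}\,a_i^2 .
\]
For $\delta$ small, independently of $n$, induction gives $a_j\le2\delta\gamma^{j-n}$, with the last sum of order $\delta^2\gamma^{j-n}$. Hence $|\theta|\ge\delta/|A|-O(\delta^2)$ at the root, for infinitely many $n$. This is a contradiction.
\end{proof}

\subsection{Isolation of tail-trivial chains}

A tail-trivial chain may be an unstable fixed point of the tree recursion, and other Gibbs measures may accumulate at it. The next proposition shows that nothing new appears within $\W$. Linearization of the recursion below the Kesten--Stigum bound was used for robust reconstruction by Janson and Mossel \cite{JM04}. In our setting the messages are neither independent nor uniformly small, and Lemma \ref{weak} compensates for both defects.

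\begin{prop}\label{isolation}
Let $\mu$ be a tail-trivial Markov chain with weights $(\pi,w)$ and $\varrho(\mu)<1$. Let $w^k\to w$ be strictly positive edge weights. Let $\nu_k\in\W$ be Gibbs measures for $(\pi,w^k)$, and suppose that $\nu_k\to\mu$. Then $\nu_k$ is a Markov chain for all large $k$.
\end{prop}

\begin{proof}
For a directed edge $c=(u,v)$, let $T_c$ be the half-tree that contains $u$ after $c$ is removed. For $n\geq1$, let $Y_n(c)$ be the set of edges $(y,y')$ directed towards $u$, where $y\in T_c$ is at distance $n$ from $u$. This set has $(2r-1)^n$ elements. We write $w^k_{uy}$ for the weight of the edge $(u,y)$, and we put $(P^k_{uy}\psi)(a)=\sum_bw^k_{uy}(a,b)\pi(b)\psi(b)$. All asymptotic notation refers to $k\to\infty$.

\smallskip
\emph{Step 1: messages.} Let $x\sim\nu_k$. Consider the partition function of the top $n$ levels of $T_c$, with boundary condition $x$ on level $n$ and with the vertex weight at $u$ omitted. View it as a function of the spin at $u$, and normalize it to have $\pi$-mean $1$.

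The conditional law of $(x_u,x_v)$, given the spins at distance at least $n$ from $\{u,v\}$, is proportional to the product of $\pi\otimes\pi$, $w^k_{uv}$, and these functions for $(u,v)$ and $(v,u)$. Since $w^k>0$, reverse martingale convergence shows that the functions converge almost surely. Denote the limit by $\psi_c=1+\theta_c$. The \emph{messages} $\psi_c$ are equivariant functions of $x$, and they satisfy
\begin{equation}\label{BP}
\psi_{(u,v)}\ \propto\prod_{y\sim u,\ y\ne v}P^k_{uy}\psi_{(y,u)} .
\end{equation}
Given the tail, the law of $x$ on a finite subtree $\Lambda$ is proportional to
\begin{equation}\label{tail-law}
\prod_{u\in\Lambda}\pi(x_u)\prod_{\{u,y\}\subset\Lambda}w^k_{uy}(x_u,x_y)\prod_{u\in\Lambda,\ y\notin\Lambda,\ y\sim u}(P^k_{uy}\psi_{(y,u)})(x_u).
\end{equation}
If the messages are almost surely constant, then \eqref{tail-law} shows that $\nu_k$ is a Markov chain. Put
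\[
v_k=\sum_{c}\E|\theta_c-\E\theta_c|^2,
\]
where the sum is over the $2r$ edges that start at $e$. We suppose that $v_k>0$ along a subsequence, restrict to it, and derive a contradiction.

\smallskip
\emph{Step 2: $\theta_c\to0$ in probability.} By convexity, the expected distance between the law \eqref{tail-law} and the marginal $\mu_\Lambda$ is at most the expected distance between $\mu_\Lambda$ and the conditional law under $\nu_k$ given the sphere of radius $n$. As $k\to\infty$, the latter tends to the same quantity for $\mu$, which is small for large $n$. So \eqref{tail-law} converges to $\mu_\Lambda$ in probability, for every $\Lambda$.

Fix $c=(u,v)$, and let $\Lambda$ consist of the levels $0,\dots,n$ of $T_c$. By tail triviality, for large $n$ there are configurations $z^a\in A^\Lambda$, $a\in A$, that have positive $\mu$-probability, agree on level $n$, and satisfy $z^a_u=a$. Let $M_k(z)$ be the product of the weights $(\pi,w^k)$ in $\Lambda$, with the vertex weight at $u$ omitted. By \eqref{BP} and \eqref{tail-law}, the quotient
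\[
\frac{M_k(z^a)}{\nu_k(x_\Lambda=z^a\mid x_u=a,\ \text{tail})}
\]
equals $\psi_c(a)$ times a factor that does not depend on $a$. Both its numerator and its denominator tend to $\mu(x_\Lambda=z^a\mid x_u=a)>0$. Hence $\psi_c\to1$ in probability. In particular, $\E\theta_c\to0$ and $v_k\to0$.

\smallskip
\emph{Step 3: a contraction inequality.} Fix $L$ so large that $(L+1)^2\Delta_L$ is small in terms of $r$ and $|A|$; in particular, $\Delta_L\le1/16$. Put $\Gamma(\theta)=|\theta|^2/(|\theta|^2+\zeta^2)$. We claim that for small $\zeta>0$ there is $\chi<1$ such that, for every fixed $j\ge1$,
\begin{equation}\label{contraction}
\Gamma(\theta_c)\le\chi^j\sum_{c'\in Y_{jL}(c)}\Gamma(\theta_{c'})+o(1),
\end{equation}
where the error term is deterministic.

It is enough to treat $j=1$. By compactness, it is enough to prove the inequality without an error term for the limiting relation $\pi(N)(1+\theta)=N$, to which \eqref{expansion} applies. If two of the $\theta_y$ have norm at least $2\zeta$, then $\sum\Gamma(\theta_y)\ge8/5$, whereas $\Gamma(\theta)<1$.

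Otherwise, put $X=\sum|\theta_y|^2$. The right side of \eqref{expansion} is then $O(\zeta\sqrt X)$, and $|\sum P_{uy}\theta_y|\le\sqrt{\Delta_LX}$. So $|\theta|^2\le X/2$ when $\zeta$ is small. Since $X$ is bounded, there is $\chi\in[5/8,1)$ with
\[
\Gamma(\theta)\le\frac{X}{X+2\zeta^2}\le\chi\,\frac X{X+\zeta^2}\le\chi\sum_y\Gamma(\theta_y).
\]
This proves the claim.

\smallskip
\emph{Step 4: large messages are rare compared with $v_k$.} For $\eta\in(0,1)$, call an edge $c$ \emph{$\eta$-large} if $\Gamma(\theta_c)>\eta$. Fix $\eta$. For large $k$, every $\eta$-large edge satisfies $|\theta_c|\le2|\theta_c-\E\theta_c|$. Summing over the edges that start at $e$, we get
\begin{equation}\label{cheb}
\sum_c\E\bigl[\Gamma(\theta_c);\ c\text{ is $\eta$-large}\bigr]\le4v_k/\zeta^2 .
\end{equation}
The constant here does not depend on $\eta$. In particular, the $\eta$-large edges have density $O(v_k)$. We now show that their density is $o(v_k)$.

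Choose $j_1$ with $\chi^{j_1}\le\eta/4$, and let $j_2\geq 1$ be arbitrary. Put
\[
n_i=j_iL,\qquad N_i=(2r-1)^{n_i},\qquad \eta_1=\frac{\eta}{2N_1},\qquad \eta_2=\frac{\eta_1}{4N_2}.
\]
Let $U$ be the union of the neighbourhoods of radius $n_1+n_2+1$ of the $\eta$-large edges. Its density is $O(v_k)$, which tends to $0$. By Lemma \ref{weak}(2), we can delete a set of density $o(v_k)$ from $U$ and leave only finite components. Choose a root uniformly in each component. Call an edge of a component \emph{inward} if it points towards the root. Call an $\eta$-large edge \emph{regular} if nothing was deleted from its neighbourhood. The irregular ones have density $o(v_k)$.

Let $c$ be regular. The half-trees $T_{c'}$, $c'\in Y_{n_1}(c)$, are disjoint. At most one of them contains the root, so all but at most one of the edges $c'$ are inward. By \eqref{contraction}, for large $k$,
\[
\eta<\frac\eta4+\sum_{c'\in Y_{n_1}(c)\text{ inward}}\Gamma(\theta_{c'})+\frac\eta4 .
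\]
So $Y_{n_1}(c)$ contains an inward $\eta_1$-large edge $c'$. Let $\mathcal E$ be the set of all edges $c'$ that arise in this way.

Apply \eqref{contraction} to $c'\in\mathcal E$. The error term is at most $\eta_1/4$, and the edges that are not $\eta_2$-large contribute at most $\eta_1/4$. Hence
\[
\sum_{c''\in Y_{n_2}(c'),\ c''\ \eta_2\text{-large}}\Gamma(\theta_{c''})\ge\frac{\eta_1}{2\chi^{j_2}} .
\]
Every such $c''$ lies in the component of $c'$, and $c'$ is the edge $n_2$ steps after $c''$ on the path to the root. So each $c''$ occurs for at most one $c'\in\mathcal E$. By mass transport and \eqref{cheb} with threshold $\eta_2$, the set $\mathcal E$ has density at most $8\chi^{j_2}v_k/(\eta_1\zeta^2)$.

Each $c'$ belongs to $Y_{n_1}(c)$ for exactly $N_1$ edges $c$. So the $\eta$-large edges have density at most
\[
\frac{8N_1\chi^{j_2}}{\eta_1\zeta^2}\,v_k+o(v_k).
\]
As $j_2$ is arbitrary, this density is $o(v_k)$.

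\smallskip
\emph{Step 5: linearization.} Let $c$ start at $e$. Iterating \eqref{BP} gives $\theta_c=\Psi_k((\theta_{c'})_{c'\in Y_L(c)})$. On a fixed neighbourhood of $0$, the maps $\Psi_k$ are rational and converge in $C^2$. By \eqref{expansion}, their limit has derivative $(\theta_{(y,y')})\mapsto\sum P_{ey}\theta_{(y,y')}$ at $0$.

Put $\xi_c=\theta_c-\E\theta_c$, and expand $\Psi_k$ around the point $(\E\theta_{c'})$, which tends to $0$. This gives
\[
\theta_c=\text{const}+\sum_{(y,y')\in Y_L(c)}P_{ey}\xi_{(y,y')}+R_c .
\]
If no edge of $Y_L(c)$ is $\eta$-large, then $|R_c|\le(\omega(\eta)+o(1))\sum|\xi_{(y,y')}|$, where $\omega(\eta)\to0$ as $\eta\to0$. The opposite event has probability $o(v_k)$ by Step 4, and $R_c$ is bounded. As $\eta$ is arbitrary, $\E|R_c|^2=o(v_k)$. Subtracting means, we find that $\xi_c$ differs from $\sum P_{ey}\xi_{(y,y')}$ by $o(\sqrt{v_k})$ in $L^2$.

Each $\xi_{(y,y')}$ is the translate by $y$ of one of the $2r$ variables attached to the edges that start at $e$. Apply Lemma \ref{weak}(1) separately to each of these variables and to each matrix entry of the operators $P_{ey}$. We obtain
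\[
v_k\le K(L+1)^2\Delta_L\,v_k+o(v_k),
\]
where $K$ depends only on $r$ and $|A|$. By the choice of $L$, the coefficient is at most $1/2$. This is the desired contradiction.
\end{proof}

\section{Annealing over sofic approximations}\label{sec:sofic}

We first prove that heat controls entropy. Write $\partial=W\setminus\Lambda$ and $p=\Prb(e\in C)$, and put
\[
H_0=H_\nu(x_\Lambda\mid x_\partial),\qquad H_1=\E_\nu H(\kappa(\cdot\mid x_\partial)).
\]
Then $Q=p(H_1-H_0)$.

\begin{proof}[Proof of Proposition \ref{secondlaw}(1)]
The move is a local rule, so $\tau_i'$ model $\nu'$. Condition on the set of centres in $V_i$, which is independent of $\tau_i$. Let $\bar\tau$ be the part of $\tau_i$ that is not resampled. It contains the $\partial$-pattern of every centre.

Given $\bar\tau$ and the centres, the entropy of $\tau'_i$ is the sum of the entropies of the kernels. Its expectation is $(pH_1+o(1))|V_i|$. The corresponding conditional entropy of $\tau_i$ is at most the sum, over the centres, of the entropy of the $\Lambda$-pattern given the $\partial$-pattern. Conditional entropy is concave and continuous in the joint law, so this sum has expectation at most $(pH_0+o(1))|V_i|$.

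Subtracting gives $H(\tau_i')\geq H(\tau_i)+(Q-o(1))|V_i|$. For the last claim, choose $\tau_i$ attaining $h_\Sigma(\nu)$ along a subsequence.
\end{proof}

The second part uses the idea of bits-back coding \cite{FH97}: the information to be stored serves as the randomness of the move.

\begin{proof}[Proof of Proposition \ref{secondlaw}(2)]
Fix $\delta>0$, a large $N$, and $s\in S$. The Bernoulli shift $Y$ carries three independent sources of randomness. The first defines $C$. The second defines, by Rokhlin's lemma, an invariant family of disjoint intervals $I=\{v,sv,\dots,s^{N-1}v\}$ that cover all of $G$ except a set of density $o(1)$. The third is used for sampling below. Here $o(1)$ refers to $N\to\infty$.

For an interval $I$, the \emph{context} is the set $C\cap I$ together with the patterns $x_{\partial v}$, $v\in C\cap I$. The \emph{data} are $(\beta_v)_{v\in I}$ and $(x_{\Lambda v})_{v\in C\cap I}$. Put $a_0=H(\beta_e)+pH_0$ and $a_1=pH_1$.

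Give the data the weight equal to the product of the one-site probabilities of the $\beta_v$ and the conditional probabilities $\nu(x_{\Lambda v}\mid x_{\partial v})$. For a fixed context, these weights sum to at most $1$. The generator $s$ acts ergodically on $(x,\beta,C)$. So, with probability $1-o(1)$, the weight is at least $e^{-N(a_0+\delta)}$. Call such data \emph{typical}. For each context, number the typical data by pairs $(i_1,i_2)$, where
\[
i_1\le M_1=\lceil e^{N(a_1-2\delta)}\rceil,\qquad i_2\le M_2=\lceil e^{N(a_0+\delta)}/M_1\rceil .
\]

For each interval and each possible context, use $Y$ to draw a list of $M_1$ independent words with law $\prod_{v\in C\cap I}\kappa(\cdot\mid x_{\partial v})$. Replace $(x_{\Lambda v})_{v\in C\cap I}$ by word number $i_1$ of the appropriate list, taking $i_1=1$ if the data are not typical. At centres outside the intervals, resample using $Y$. The lists are independent of everything else, so the resulting process $x'$ has law exactly $\nu'$. The contexts are unchanged.

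By the ergodic theorem, with probability $1-o(1)$ the written word has conditional probability at most $e^{-N(a_1-\delta)}$. In that case it occurs elsewhere in the list with probability at most $e^{-N\delta}$. Call $I$ \emph{successful} if its data are typical and the written word occurs only once in the list. For such an interval, $i_1$ can be read from $x'$ and $Y$.

Let $\beta'$ record $i_2$ at the first point of each successful interval, and a blank at its other points. At every $v$ outside the successful intervals, let $\beta'$ record $(\beta_v,x_{\Lambda v})$. Then $(x',\beta',Y)$ determines $(x,\beta)$, and
\[
H(\beta'_e)\le N^{-1}\log M_2+o(1)\le\max\{a_0-a_1,0\}+3\delta+o(1).
\]
Since $a_0-a_1=H(\beta_e)-Q$, this finishes the proof.
\end{proof}

We turn to Theorem \ref{annealing}. Fix a tail-trivial Markov chain $\mu$, with the path $(\mu_t)$ of Lemma \ref{path}. Fix also a starting measure
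\begin{equation}\label{start}
\nu_0\in\W\qquad\text{with}\qquad h_{\Sigma_0}(\nu_0)\ge f(\nu_0).
\end{equation}
Let $\K$ be the closure of the set of pairs $(\nu,f(\nu_0)+Q)$ such that some protocol, possibly empty, sends $\nu_0$ to $\nu$ with heat $Q$. By continuity, if $(\nu,z)\in\K$ and a move sends $\nu$ to $\nu'$ with heat $Q$, then $(\nu',z+Q)\in\K$. Proposition \ref{secondlaw}(1), upper semicontinuity and \eqref{sigma0} show that
\begin{equation}\label{K}
(\nu,z)\in\K\quad\Longrightarrow\quad\nu\in\W\ \text{ and }\ z\le f(\nu)\le F(m(\nu)).
\end{equation}

Let $t<1$ and $(\nu,z)\in\K$. Write $\hat m=m(\nu)$, and let $\hat\pi$ be its vertex marginal. Define the free energy
\begin{align}
\Phi_t(\nu,z)&=F(\hat m)-z+\sum_{s\in S}\KL(\hat m_s\,\|\,m^t_s)\label{Phi1}\\
&=-z-\sum_{s\in S}\sum_{a,b}\hat m_s(a,b)\log m^t_s(a,b)-(2r-1)H(\hat\pi).\label{Phi2}
\end{align}
It is continuous and nonnegative on $\K$, and its sublevel sets are compact. So it attains its minimum $D(t)$. By \eqref{Phi2}, $D$ is continuous on $[0,1)$.

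\begin{lem}\label{minimizer}
Let $(\nu,z)$ minimize $\Phi_t$, and suppose that $\hat\pi>0$. Then $\nu$ is a Gibbs measure for the vertex weights $\hat\pi^{-(2r-1)}$ and the edge weights $m^t_s$.
\end{lem}

\begin{proof}
Fix a finite set $\Lambda$, and a finite set $W$ containing $\Lambda$ and its neighbours. Let $\kappa$ be the Gibbs kernel on $\Lambda$ for the stated weights. Admissible sets of centres exist for every small density $p$: take the vertices $v$ whose i.i.d.\ label is smallest in $W^{-1}Wv$, and thin them independently.

Each edge that meets $\Lambda v$ lies in $Wv$, and these windows are disjoint. So the move changes $\hat m$ and $z$ linearly in $p$. Let $E_0$ and $E_1$ be the expected sums of the logarithms of the weights that meet $\Lambda$, before and after resampling $x_\Lambda$. By \eqref{Phi2}, the derivative of $\Phi_t$ in $p$ at $p=0$ is
\[
(E_0+H_0)-(E_1+H_1)=-\E_\nu\,\KL\bigl(\nu(x_\Lambda\in\cdot\mid x_\partial)\,\big\|\,\kappa(\cdot\mid x_\partial)\bigr).
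\]
By minimality this derivative is nonnegative, so the relative entropy vanishes. Letting $W$ increase to $G$ gives the Gibbs property.
\end{proof}

\begin{lem}\label{constant}
Let $J\subset[0,1]$ be a compact interval on which $\varrho(\mu_t)<1$. There is $\delta>0$ with the following properties.
\begin{enumerate}
\item If $t\in J\setminus\{1\}$ and $D(t)<\delta$, then every minimizer $(\nu,z)$ of $\Phi_t$ has $\nu=\mu_t$.
\item If $D(t)<\delta$ for some $t\in J\setminus\{1\}$, then $D$ is constant on $J\setminus\{1\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (1) fails for every $\delta$. Then there are $t_k\to t_*$ in $J$ with $t_k<1$ and $D(t_k)\to0$, and minimizers $(\nu_k,z_k)$ with $\nu_k\ne\mu_{t_k}$. By \eqref{K} and \eqref{Phi1},
\[
m(\nu_k)\to m^{t_*},\qquad F(m(\nu_k))-f(\nu_k)\to0 .
\]
Every limit point of $(\nu_k)$ therefore has edge marginal $m^{t_*}$ and $f$-invariant $F(m^{t_*})$. So $\nu_k\to\mu_{t_*}$. In particular, the vertex marginals $\hat\pi_k$ tend to $\pi$.

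We apply Lemma \ref{minimizer} and move part of the vertex weights onto the edges. This shows that $\nu_k$ is a Gibbs measure for the vertex weights $\pi$ and the edge weights
\[
w^k_s(a,b)=\frac{m^{t_k}_s(a,b)}{\phi_k(a)\phi_k(b)},\qquad \phi_k=(\hat\pi_k^{2r-1}\pi)^{1/(2r)} .
\]
These weights are positive, and they converge to the edge weights of $\mu_{t_*}$. By Lemma \ref{path} and Proposition \ref{isolation}, $\nu_k$ is a Markov chain for large $k$.

Fix such a $k$ and drop it from the notation. Being Gibbs for positive weights, $\nu$ has full support. Being a Markov chain, it is also Gibbs for the vertex weights $\hat\pi^{-(2r-1)}$ and the edge weights $\hat m_s$. Compare the two descriptions, and put $u_s=\log(\hat m_s/m^t_s)$. The sum of the functions $u_s$ over the edges at a vertex does not depend on the spin at that vertex, whatever the neighbouring spins are. Hence $u_s(a,b)=u_s'(a)+u_s''(b)$, where $\sum_{s\in S}(u'_s+u''_s)$ is a constant function.

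It follows that $\sum_su_s$ has the same expectation under $\hat m$ and under $m^t$. This says that
\[
\sum_s\KL(\hat m_s\,\|\,m^t_s)=-\sum_s\KL(m^t_s\,\|\,\hat m_s).
\]
So $\hat m=m^t$, and $\nu=\mu_t$. This contradiction proves (1).

For (2), let $D(t)<\delta$. Evaluate $\Phi_{t'}$ at a minimizer of $\Phi_t$, and use (1). This gives
\[
D(t')\le D(t)+\sum_s\KL(m^t_s\,\|\,m^{t'}_s)=D(t)+O(|t-t'|^2),
\]
locally uniformly on $[0,1)$. If $D(t')<\delta$, the same holds with $t$ and $t'$ exchanged. So $D$ is locally constant on the relatively open set $\{D<\delta\}$ of $J\setminus\{1\}$. Since $D$ is continuous and $J\setminus\{1\}$ is connected, (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{annealing}]
First take $\nu_0=\pi^G$. It satisfies \eqref{start}, and $D(0)=0$. By Lemmas \ref{path} and \ref{KS}, $\varrho(\mu_t)<1$ for all $t<1$. Apply Lemma \ref{constant} to the intervals $[0,t]$. We get $D(t)=0$, and hence $(\mu_t,F(m^t))\in\K$, for every $t<1$. Letting $t\to1$ gives $(\mu,f(\mu))\in\K$. This means that $\pi^G$ leads to $\mu$ with heat $f(\mu)-H(\pi)$.

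Now let $\varrho(\mu)\ne1$, so that $\varrho(\mu)<1$. By \eqref{K} and Proposition \ref{secondlaw}(1), what we have just proved shows that $\mu\in\W$ and $h_{\Sigma_0}(\mu)\ge f(\mu)$. So we may start again with $\nu_0=\mu$. Evaluating $\Phi_t$ at $(\mu,f(\mu))$ gives
\[
D(t)\le\sum_s\KL(m_s\,\|\,m^t_s)\le r\log(1/t),
\]
which tends to $0$ as $t\to1$. Lemma \ref{constant}, with $J=[0,1]$, shows that $D$ is constant on $[0,1)$, and therefore equal to $0$. At $t=0$ we obtain $(\pi^G,H(\pi))\in\K$. So $\mu$ leads to $\pi^G$ with heat $H(\pi)-f(\mu)$.
\end{proof}

\end{document}
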